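\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{defi}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\lr}[1]{\langle #1\rangle}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\fM}{\mathfrak M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
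\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\sB}{\mathsf B}
\newcommand{\step}[1]{\smallskip\noindent\underline{#1}}

\begin{document}

\title[Landau equation in the critical Morrey space]{Existence, uniqueness and smoothing estimates for the homogeneous Landau-Coulomb equation with large data in the critical Morrey space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the spatially homogeneous Landau-Coulomb equation has a global smooth solution for every initial probability measure $f_0$ that has finite energy and is not supported on a line. The solution is unique if $\int_{B_r(x)}\lr v^3df_0\le Mr$ for all balls, however large $M$ is. This covers $H^{-1/2}_3\cap L^1_3$, weighted weak $L^{3/2}$, and measures carried by curves. Uniqueness persists slightly beyond the critical scaling. The main tools are a local inequality for the Fisher information and an energy estimate for the Coulomb potential with a weight adapted to the datum.
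\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Landau equation describes the relaxation of a plasma under Coulomb collisions. For a velocity distribution $f(t,v)\ge0$, $v\in\R^3$, that does not depend on position, it reads
\begin{equation}\label{landau}
\pa_tf=Q(f,f):=\na\cdot\big(A[f]\na f-b[f]f\big),\qquad f|_{t=0}=f_0,
\end{equation}
where
\[
A[f]=a*f,\qquad b[f]=\na\cdot A[f],\qquad a(z)=\frac1{|z|}\Big(\Id-\frac{z\otimes z}{|z|^2}\Big)=\na^2|z|.
\]

\subsection{Basic properties of the equation}
We use the two potentials
\[
\Phi[f]:=\tr A[f]=2|\cdot|^{-1}*f,\qquad \Gamma[f]:=|\cdot|^{-2}*f,
\]
and omit the argument $f$ when it is clear. The tensor $\pa_kA_{ij}$ is totally symmetric, and
\begin{equation}\label{basic}
b=\na\Phi,\quad -\Delta\Phi=8\pi f,\quad 0\le A\le\tfrac12\Phi\,\Id,\quad |\na A|\ls\Gamma,\quad \Phi^2\le4\|f\|_{L^1}\Gamma .
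\end{equation}
The weak formulation of \eqref{landau} is
\begin{equation}\label{weak}
\frac d{dt}\int f\varphi\,dv=\int f\big(A:\na^2\varphi+2b\cdot\na\varphi\big)dv .
\end{equation}
The kernel of $b$ is odd, so after symmetrization the right side is at most $C\|\na^2\varphi\|_{L^\infty}\int f\Phi$ in absolute value. Smooth decaying solutions conserve mass, momentum and energy, and their entropy $\int f\log f$ does not increase.

If $f$ solves the equation, so does $\tau f(\tau t,x_0+rv)$ for all $\tau,r>0$. Since $Q(f,f)=A:\na^2f+8\pi f^2$, the usual model is $\pa_tf=\Delta f+8\pi f^2$, which retains only the scaling $\tau=r^2$. A space of data is called \emph{critical} if, apart from a weight at infinity, its norm is invariant under translations and under $f_0\mapsto r^2f_0(r\,\cdot)$. Examples are $L^{3/2}$ and $\dot H^{-1/2}$.

\subsection{Previous work}
We recall the results closest to ours.

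\smallskip
\noindent$\bullet$ \underline{\bf Weak solutions.} Villani \cite{V} constructed global $H$-solutions for data in $L^1_2\cap L\log L$. Desvillettes \cite{D} showed that they are weak solutions.

\smallskip
\noindent$\bullet$ \underline{\bf Fisher information and smooth solutions.} Guillen and Silvestre \cite{GS} proved that the Fisher information does not increase, and deduced that there is no blow-up. Global smooth solutions for data with finite entropy and additional moments were then obtained by S.~Ji \cite{J}, who needs five moments, and in \cite{DGGL}. Recently Xu \cite{X} proved a priori bounds at positive times, on a weighted Fisher information and on the $L^\infty$ norm, that depend only on mass, energy and entropy.

\smallskip
\noindent$\bullet$ \underline{\bf Uniqueness.} Fournier \cite{F} proved uniqueness in $L^1_tL^\infty_v$. For data in weighted $L^p$ with $p>3/2$, see \cite{CG,GL}. In weighted $L^{3/2}$, existence is due to Golding, Gualdani and Loher \cite{GGL} and uniqueness to Gualdani and Sun \cite{GuS}. He, J.~Ji and Luo \cite{HJL} constructed global solutions for $f_0\in H^{-1/2}_3\cap L^1_7\cap L\log L$. They proved uniqueness under the stronger assumptions $f_0\in L^1_{11}$ and $\log^{\mathsf s}(2+\lr D)\lr v^5f_0\in H^{-1/2}$ with $\mathsf s>1/2$. Tabary \cite{T} proved a weak-strong principle by relative entropy.

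\subsection{Goals and difficulties}
For the semilinear model, uniqueness fails in $L^p$ when $p<3/2$ \cite{HW}. Whether this threshold means anything for \eqref{landau} is asked in \cite{HJL} and again in \cite{GGN}. We consider two questions.

{\bf (Q1)} Is \eqref{landau} well posed for data of any size in the largest critical space?

{\bf (Q2)} Does uniqueness stop at the critical scaling?

\smallskip
There are two obstacles.

\noindent$\bullet$ A datum in $L^{3/2}$ or $H^{-1/2}$ is a smooth function plus a small one. This is false for a singularity like $|v|^{-2}$, which is large at every scale. The natural Gronwall rate for the difference of two solutions is then $C/t$ with $C$ large, and such a rate does not give uniqueness.

\noindent$\bullet$ We do not want to assume that the solution lies in a critical space near $t=0$. So there is no critical norm to which a continuity argument in time could be applied.

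\subsection{Notations, main results and strategies}

\subsubsection{Notations}
We write $\lr v=(1+|v|^2)^{1/2}$, $B_r=B_r(0)$, $f_*=f(v_*)$ and $f(t,E)=\int_Ef(t,v)dv$. A subscript $l$ on a function space stands for the weight $\lr v^l$. The notation $X\ls Y$ means $X\le CY$, and $X\sim Y$ means $X\ls Y\ls X$. We denote by $W_1$ the Wasserstein distance of order one, and by $\cR=\na^2\Delta^{-1}$ the matrix of second-order Riesz transforms.

\subsubsection{Function spaces}
For a measure $\mu\ge0$ and $0\le\sigma\le1$, let
\[
\|\mu\|_{\fM,\sigma}:=\sup\Big\{\frac1r\int_{B_r(x)}\lr v^3d\mu:\ x\in\R^3,\ r>0,\ r\ge\sigma\lr x^{-3/2}\Big\},\qquad \|\mu\|_\fM:=\|\mu\|_{\fM,0}.
\]
Thus $\|\cdot\|_\fM$ is a weighted Morrey norm, and $\|\cdot\|_{\fM,\sigma}$ ignores the smallest scales.

\begin{defi}\label{defsol}
Let $f_0$ be a probability measure. A \emph{solution} on $[0,T]$ is a function $f\ge0$ on $(0,T]\times\R^3$ with the following properties. All $\pa_v^\beta f$ and $\pa_t\pa_v^\beta f$ are continuous, and $\pa_tf=Q(f,f)$. Each $f(t)$ has mass one, $\sup_t\int\lr v^2f(t)<\infty$, and $f(t)\to f_0$ narrowly as $t\to0$. A \emph{global solution} is a solution on every $[0,T]$.

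For $M\ge1$, the class $\cS(M,T)$ consists of the solutions such that, for $0<t\le T$ and $v\in\R^3$,
\begin{equation}\label{class}
\int\lr{v_*}^2f(t,v_*)dv_*\le M,\qquad \int_{|v-v_*|\ge\lr v/M}a(v-v_*)f(t,v_*)dv_*\ge\frac{\Id}{M\lr v^3}.
\end{equation}
\end{defi}

The class $\cS(M,T)$ only records constants. Every solution whose datum is not supported on a line belongs to it for some $M$ (Corollary \ref{inclass}).

\subsubsection{Main results}

\begin{thm}[Existence and uniqueness]\label{main}
Let $f_0$ be a probability measure with finite second moment that is not supported on a line.
\begin{itemize}
\item[(1).] Equation \eqref{landau} has a global solution.
\item[(2).] If $\|f_0\|_\fM<\infty$, the solution is unique on every interval $[0,T]$, and
\[
\sup_{0<t\le T}\big(\|f(t)\|_\fM+t\|f(t)\|_{L^\infty}\big)<\infty .
\]
\item[(3).] There is a universal nonincreasing function $\omega:(0,1]\to[1,\infty)$, with $\omega(0+)=\infty$ and $\omega(\sigma/2)\le\sqrt2\,\omega(\sigma)$, such that uniqueness still holds if $\|f_0\|_{\fM,\sigma}=O(\omega(\sigma))$ as $\sigma\to0$.
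\end{itemize}
\end{thm}

We comment on the statement.
\begin{itemize}
\item[(i).] A smooth bump of height one and radius $r\le1$ has $H^{1/2}$ norm $O(r)$. Hence $\|f_0\|_\fM\ls\|f_0\|_{H^{-1/2}_3}+\|f_0\|_{L^1_3}$. The solutions of \cite{HJL} are smooth for $t>0$, so (2) gives uniqueness in the whole existence class of that paper, with no logarithm and no extra weight.
\item[(ii).] By the same test, every nonnegative element of a critical Banach space of distributions satisfies $\mu(B_r(x))\ls r$. In this sense $\fM$ is the largest critical space, and (2) answers (Q1). It applies when $\lr v^3f_0\in L^{3/2,\infty}$, and to the uniform measure on a circle.
\item[(iii).] Part (3) applies to $f_0=c|v|^{-2}\omega(|v|)\mathbf 1_{|v|\le1}$, which lies in no critical space. So the answer to (Q2) is no.
\item[(iv).] Part (1) needs neither finite entropy nor any moment beyond the energy.
\item[(v).] We do not prove uniqueness for all data in $L^1_2\cap L\log L$, nor in a whole weighted $L^p$ space with $p<3/2$. The function $\omega$ given by the proof grows extremely slowly. Uniqueness is asserted among solutions that are smooth for $t>0$, and not among all $H$-solutions.
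\end{itemize}

Theorem \ref{main} follows from two quantitative results. In both, $T_0\in(0,1/128]$ is an absolute constant, $T\le T_0$, and $C$ depends only on $M$.

\begin{thm}[Smoothing estimates]\label{smooth}
Let $f\in\cS(M,T)$ and $0<t\le T$.
\begin{itemize}
\item[(1).] $\displaystyle\int\lr v^{-6}\frac{|\na f(t)|^2}{f(t)}dv+\|\lr v^{-1}\Gamma(t)\|_{L^\infty}\le C/t$.
\item[(2).] If $\|f_0\|_{\fM,\sigma}\le M$ and $t\ge\sigma^2$, then $\|f(t)\|_\fM+\sqrt t\,\|\lr v^{3/2}\Gamma(t)\|_{L^\infty}\le C$.
\item[(3).] If $\|f_0\|_\fM\le M$, then $\|f(t)\|_{L^\infty}\le C/t$.
\end{itemize}
\end{thm}

\begin{thm}[Stability]\label{stab}
Let $f,g\in\cS(M,T)$ with $\|f_0\|_\fM,\|g_0\|_\fM\le M$. Then
\[
\sup_{0<t\le T}\|f(t)-g(t)\|_{\dot H^{-2}}\le C\,W_1(f_0,g_0)^{1/16}.
\]
\end{thm}

\subsubsection{Main strategy}
The proof has three parts.

\smallskip
$(i).$ \underline{Local Fisher information.} We bound the Fisher information in a ball using only nearby mass. The two-particle formulation and the inequality on the sphere come from \cite{GS}, and the use of the dissipation to obtain a Riccati inequality comes from \cite{J}. Comparing the weight with a collision-invariant one, and separating close pairs from distant ones, was done by Xu \cite{X} for the weight $\lr v^{-1}$. Our weight has compact support, and we treat its center as a variable. The large diffusion created by distant particles then becomes a second-order operator in the center, and the maximum principle disposes of it.

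\smallskip
$(ii).$ \underline{Induction on scales.} We propagate the Morrey bound from large radii to small ones. At the largest radii it follows from the energy bound.

\smallskip
$(iii).$ \underline{A weight adapted to the datum.} As in \cite{HJL,AGS,GuS}, we estimate the difference of two solutions in a negative Sobolev norm. Mass concentrated at one scale increases the diffusion at all smaller scales, and strong diffusion makes the Gronwall rate small. So the rate cannot be large along a long chain of nearby points at decreasing scales. We turn this into a Muckenhoupt weight that lowers the rate from $C/t$ to $1/(10t)$.

\subsection{Organization of the paper}
Section \ref{sec2} contains the local estimates and the equation for $\Phi$. Theorems \ref{smooth}, \ref{stab} and \ref{main} are proved in Sections \ref{sec3}, \ref{sec4} and \ref{sec5}. The known results that we use are stated in the Appendix.

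\section{Analysis of the collision operator}\label{sec2}

\subsection{Coercivity estimate}
We start with a variant of the classical bound of \cite{DV}.

\begin{prop}\label{coer}
Let $R,d,m>0$. Suppose that, for every line, the points of $B_R$ at distance at least $d$ from the line have $\mu$-measure at least $m$. Then $\mu$ satisfies the second inequality in \eqref{class}, with $M=M(R,d,m)$.
\end{prop}

\begin{proof}
Let $|e|=1$, and let $v_*\in B_R$ be at distance at least $d$ from $v+\R e$. Then $|v-v_*|\ge d$, so $|v-v_*|\sim\lr v$ with constants depending on $R,d$. Moreover $a(v-v_*)e\cdot e\ge d^2|v-v_*|^{-3}$. Integrate in $v_*$.
\end{proof}

By tightness and equi-integrability, the hypothesis holds uniformly for probability densities with bounded energy and entropy.

Next, let $f_0$ not be supported on a line. Choose three noncollinear points $x_i$ in its support, and $d>0$ such that every line is at distance at least $2d$ from one of them. Choose $\varphi_i\in C_c^\infty(B_d(x_i))$ with $0\le\varphi_i\le1$ and $\int\varphi_i\,df_0>0$. Then Proposition \ref{coer} applies to every $\mu$ with
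\begin{equation}\label{three}
\int\varphi_i\,d\mu\ge m,\qquad i=1,2,3.
\end{equation}

\begin{cor}\label{inclass}
A solution on $[0,T]$ is positive for $t>0$. If $f_0$ is not supported on a line, the solution belongs to $\cS(M,T)$ for some $M$.
\end{cor}

\begin{proof}
For $t>0$ the matrix $A$ is continuous and positive definite, and $\pa_tf\ge A:\na^2f$. The strong maximum principle gives $f>0$. The functions $\int\varphi_if(t)$ are therefore positive and continuous on $[0,T]$, so \eqref{three} holds uniformly.
\end{proof}

\subsection{Local Fisher information}
In this subsection and the next, $f$ is a solution of any finite positive mass, so that the results apply after rescaling. Put $\eta(v)=(1-|v|^2)_+$, $\chi=\eta^{40}$, and
\[
\cI(t,x):=\int\chi(v-x)\frac{|\na f|^2}f\,dv,\qquad \bar A(t,x):=\int_{|v_*-x|\ge2}a(x-v_*)f_*\,dv_* .
\]

\begin{prop}\label{fisher}
Let $K,\sB\ge1$. Suppose that at a point $(t,x)$
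\begin{equation}\label{lochyp}
\begin{gathered}
f(t,B_2(x))\le K,\qquad \int\lr{v_*-x}^{-2}f_*\,dv_*\le\sB,\\
\int_{|v-v_*|\ge1}a(v-v_*)f_*\,dv_*\ge K^{-1}\Id\quad\text{for }v\in B_1(x).
\end{gathered}
\end{equation}
Then at this point, with $c,C>0$ depending only on $K$,
\[
\pa_t\cI-\bar A:\na_x^2\cI+c\,\cI^2\le C\sB^4 .
\]
\end{prop}

\begin{proof}
Take $x=0$. Write $p=\na\log f$, $H=\na^2\log f$, and
\[
\cJ:=\int\chi f\big(|H|^2+|p|^4\big)dv .
\]
In this proof $c_0,C_0$ are absolute constants. The constant $C$ may depend on $K$ and on a parameter $\ell_0\le1/2$, which is fixed at the end in terms of $K$. From $\int\chi f|p|^4=-\int f\,\na\cdot(\chi|p|^2p)$ and Young's inequality, and from Cauchy--Schwarz,
\begin{equation}\label{J}
\cJ\le C_0\int\chi f|H|^2+C_0K,\qquad \cI\le\int\eta^{20}f|p|^2\le(K\cJ)^{1/2}.
\end{equation}

\step{Step 1: Splitting of the operator.}
Let $y=(v+v_*)/2$, $z=v-v_*$, $\rho=|z|$, $F=ff_*$ and $\na_-=\na_v-\na_{v_*}=2\na_z$. Fix a smooth $\zeta$ with $\mathbf 1_{[0,1/2]}\le\zeta\le\mathbf 1_{[0,1]}$ on $[0,\infty)$, and set
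\[
\ell=\ell_0\eta(y)^2,\qquad \theta=\zeta(\rho/\ell)\quad(\theta=0\text{ if }\ell=0).
\]
Since $\eta$ is $2$-Lipschitz, $\eta(v)\sim\eta(y)\sim\eta(v_*)$ on $\{\rho\le\ell\}$. For $v\in B_1$ the function $\theta$ is smooth, $|\na^k\theta|\le C_k\rho^{-k}$, and $\theta=1$ if $\rho\le\ell_0\eta(v)^2/8$. On $B_1$ define
\[
Q_1=\na_v\cdot\int\theta^2a(z)\na_-F\,dv_*,\qquad Q_2=Q(f,f)-Q_1 .
\]
Then $\pa_t\cI=\cD_1+\cD_2$, where $\cD_j=\int\chi\,(2p\cdot\na Q_j-|p|^2Q_j)\,dv$.

\step{Step 2: Distant pairs.}
We have $Q_2=A':\na^2f+b'\cdot\na f+c'f$, where $A'=\int(1-\theta^2)af_*\,dv_*\ge K^{-1}\Id$. The coefficients $b'$ and $c'$ are integrals against $f_*$ of first and second derivatives of $(1-\theta^2)a$. Derivatives of order $k$ of this kernel are $O(\rho^{-1-k})$ and vanish for $\rho<\ell_0\eta(v)^2/8$. Hence, on $B_1$,
\[
|A'-\bar A|+|\na A'|+|\na^2A'|+|b'|+|\na b'|+|c'|+|\na c'|\le C\sB\eta^{-8}.
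\]
With $e=f|p|^2$, direct differentiation gives
\begin{align*}
2p\cdot\na Q_2-|p|^2Q_2={}&A':\na^2e+b'\cdot\na e+c'e-2f\tr(HA'H)\\
&+2fp_k\big(\pa_kA':(H+p\otimes p)+\pa_kb'\cdot p+\pa_kc'\big).
\end{align*}
Multiply by $\chi$ and integrate the first two terms by parts. Since $\int e\,\na^2\chi=\na_x^2\cI$,
\[
\cD_2\le\bar A:\na_x^2\cI-\frac2K\int\chi f|H|^2+C\sB\int\eta^{30}f\big(1+|p|^3+|p||H|\big).
\]
By \eqref{J} and Young's inequality,
\begin{equation}\label{D2}
\cD_2\le\bar A:\na_x^2\cI-c_0K^{-1}\cJ+C\sB^4 .
\end{equation}

\step{Step 3: Close pairs, with a collision-invariant weight.}
Let $(e_k)$ be the canonical basis, and put
\[
\beta=\theta\rho^{-3/2},\quad V_k=(e_k\times z)\cdot\na_z,\quad \xi_k=\beta\,e_k\times z,\quad \cL_k=\xi_k\cdot\na_-=2\beta V_k .
\]
The operators $\cL_k$ are skew-adjoint, and $\cQ:=\sum_k\cL_k^2=4\beta^2\Delta_{\Sp}$ acts on the variable $z/\rho$. We have $Q_1=\int\cQ F\,dv_*$. Thus $\cD_1=\cD(\chi(v))$, where for a weight $m(v,v_*)$
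\[
\cD(m):=\iint m\big(2p\cdot\na_v\cQ F-|p|^2\cQ F\big)dv\,dv_* .
\]
All double integrals in this proof are over $\{\rho\le\ell\}$. The function $F$ is smooth and even in $z$, so $V_kF=O(\rho^2)$ and $\na\cQ F=O(\rho^{-2})$. The integrals therefore converge, and the integrations by parts below leave no term at $z=0$. Set
\begin{gather*}
\Omega=(V_k\log F)_{k}=\tfrac12z\times(p-p_*),\qquad q=|p|+|p_*|,\\
\cG^2=\beta^2\big(|\na_y\Omega|^2+|\na_z\Omega|^2+\rho^{-2}|\Omega|^2\big),\qquad \cE=\ell^{-3/2}q .
\end{gather*}
Note that $\rho^{-3/2}|\na\theta||\Omega|\le C_0\cE$.

By symmetry in $(v,v_*)$, $\cD(\chi(y))$ is the derivative in the direction $\cQ F$ of
\[
\iint\frac{\chi(y)}F\Big(\frac14|\na_yF|^2+(\pa_\rho F)^2+\rho^{-2}\sum_k(V_kF)^2\Big).
\]
Each $\pa\in\{\pa_{y_i},\pa_\rho,V_k\}$ commutes with $\Delta_{\Sp}$. So the derivative of $\int_{\Sp}(\pa F)^2/F$ in that direction is
\[
-8\int_{\Sp}F\big(\beta^2|\na_{\Sp}\pa\log F|^2+2\beta\,\pa\beta\,\na_{\Sp}\log F\cdot\na_{\Sp}\pa\log F\big).
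\]
Since $\Omega=(z/\rho)\times\na_{\Sp}\log F$ and $V_k\beta=0$, we obtain
\begin{align*}
\cD(\chi(y))\le{}&-\iint\chi(y)F\beta^2\Big[2|\na_y\Omega|^2+8\Big(|\pa_\rho\Omega|^2-\frac3\rho\,\Omega\cdot\pa_\rho\Omega+\frac{|\na_{\Sp}\Omega|^2}{\rho^2}\Big)\Big]\\
&+C_0\iint\chi(y)F\cG\cE .
\end{align*}
We have $3\rho^{-1}\Omega\cdot\pa_\rho\Omega\le\frac34|\pa_\rho\Omega|^2+3\rho^{-2}|\Omega|^2$. Lemma \ref{GSlem}(i) gives $\int_{\Sp}F|\na_{\Sp}\Omega|^2\ge\frac{19}4\int_{\Sp}F|\Omega|^2$. As $19/4>3$,
\begin{equation}\label{Dinv}
\cD(\chi(y))\le\iint\chi(y)F\big(-c_0\cG^2+C_0\cE^2\big).
\end{equation}

\step{Step 4: Close pairs, the remainder.}
Let $m=\chi(v)-\chi(y)$, and write $\eta$ for $\eta(y)$. Then $|m|\le C_0\rho\eta^{39}$ and $|\na_-m|\le C_0\eta^{39}$. Put $\psi_k=\cL_k\log F=2\beta\Omega_k$. We use $\cL_k^2F=\cL_k(F\psi_k)$, $\cL_kp=H\xi_k$, and $[\pa_{v_i},\cL_k]=\pa_{v_i}\xi_k\cdot\na_-$, which is also skew-adjoint. One integration by parts gives
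\begin{align*}
\cD(m)=-\sum_k\iint F\Big[&2m\,H\xi_k\cdot\na_v\psi_k+2m\,\psi_k\,\pa_{v_i}\xi_{k,j}H_{ij}+2\psi_k\,p_i\,\pa_{v_i}\xi_k\cdot\na_-m\\
&+(\cL_km)\big(\psi_k|p|^2+2p\cdot\na_v\psi_k\big)\Big].
\end{align*}
Since $H$ is symmetric, $\psi_k\,\pa_{v_i}\xi_{k,j}H_{ij}=2\Omega_k\na_v\beta\cdot H\xi_k$. Differentiating $\psi_k=\xi_k\cdot(p-p_*)$ gives $|H\xi_k|\le|\na_v\psi_k|+C_0\rho^{-3/2}q$. Moreover,
\[
|\na_v\psi_k|+|\Omega||\na_v\beta|\le C_0(\cG+\cE),\qquad|\psi_k|\le2\rho\,\cG,\qquad|\xi_k|+\rho|\na_v\xi_k|\le C_0\rho^{-1/2}.
\]
The bracket is therefore bounded by
\[
C_0\eta^{39}\big[\rho(\cG+\cE)^2+\rho^{-1/2}q(\cG+\cE)+\rho^{1/2}q^2\cG\big].
\]
Recall that $\rho\le\ell_0\eta^2$. If $\ell_0$ is below an absolute constant, Young's inequality and \eqref{Dinv} absorb $\cG$, and
\[
\cD_1\le C_0\iint F\big(\ell_0^{-3}\eta^{34}q^2+\eta^{38}\rho^{-1}q^2+\ell_0\eta^{40}q^4\big).
\]
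By symmetry we may replace $q$ by $|p|$. Cauchy--Schwarz, Hardy's inequality and \eqref{J} give
\[
\sup_v\int\frac{\eta(v_*)^{18}f_*}{|v-v_*|}dv_*\le2K^{1/2}\big\|\na(\eta^{18}\sqrt f)\big\|_{L^2}\le C(1+\cJ^{1/4}).
\]
Using \eqref{J} again, $\cD_1\le C(1+\cJ^{3/4})+C_0\ell_0K\cJ$. Choose $\ell_0$ to be a small absolute multiple of $K^{-2}$ and add \eqref{D2}. The proposition follows from $\cI^2\le K\cJ$.
\end{proof}

\subsection{Local smoothing and local mass}

\begin{prop}\label{local}
Let $K\ge1$, $L\ge10$ and $S,\eps\in(0,1]$. Suppose that for $0<t\le S$ and $|x|\le L$, \eqref{lochyp} holds with $\sB=K/\sqrt S$, and $\tr\bar A\le\eps L^2/S$. Then, for $0<t\le S$ and with $C=C(K)$,
\begin{gather}
\cI(t,x)+\Gamma(t,x)\le C/t\qquad(|x|\le L/2),\label{loc1}\\
f(t,B_1)\le\sup_{|x|\le L}f_0(B_2(x))+32\eps K+C\sqrt t .\label{loc2}
\end{gather}
\end{prop}

\begin{proof}
We use a barrier of Keller--Osserman type. The function $\phi=L^4(L^2-|x|^2)^{-2}\ge1$ satisfies $|\na^2\phi|\ls L^{-2}\phi^2$. For $t_0>0$ and $C'=C'(K)$ large, $Z=C'\big((t-t_0)^{-1}+\phi/S\big)$ therefore satisfies
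\[
\pa_tZ-\bar A:\na^2Z+cZ^2\ge CK^4S^{-2},
\]
with $c,C$ from Proposition \ref{fisher}. It is infinite on the parabolic boundary of $(t_0,S]\times B_L$. At a positive maximum of $\cI-Z$ the two differential inequalities would give $\cI^2\le Z^2$. Hence $\cI\le Z$, and we let $t_0\to0$. Hardy's inequality gives $\Gamma\le C(\cI+\sB)$, which completes \eqref{loc1}.

Next let $u(t,x)=\int\chi_0(v-x)f\,dv$, with $\chi_0$ smooth and $\mathbf 1_{B_1}\le\chi_0\le\mathbf 1_{B_{3/2}}$. Take $|x|\le L/4$. In \eqref{weak}, the particles $v_*\notin B_2(x)$ contribute $\bar A:\na_x^2u+O(K\sB)$. After symmetrization, the others contribute at most
\[
C\iint_{B_2(x)\times B_2(x)}\frac{ff_*}{|v-v_*|}\le CK^{3/2}\sup_{B_2(x)}\Gamma^{1/2}.
\]
Thus $\pa_tu\le\bar A:\na_x^2u+Ct^{-1/2}$. The function $u$ is continuous up to $t=0$ and bounded by $K$. The maximum principle on $B_{L/4}$ gives
\[
u(t,x)\le\sup_{B_{L/4}}u(0,\cdot)+16K\big(|x|^2L^{-2}+2\eps t/S\big)+C\sqrt t .
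\]
At $x=0$ this implies \eqref{loc2}.
\end{proof}

\subsection{The equation for the Coulomb potential}

\begin{prop}\label{poteq}
On any time interval on which $\Gamma$ is bounded, a solution satisfies
\[
\pa_t\Phi=\na\cdot(A\na\Phi)+\cR:G[f],\qquad G[f]:=|b|^2\Id-b\otimes b-2(b\cdot\na)A,
\]
in the sense of distributions.
\end{prop}

\begin{proof}
We have $Q=\pa_{ij}(A_{ij}f)-2\pa_i(b_if)$, $-8\pi f=\pa_kb_k$, and $b_i\pa_kb_k=\pa_k(b_ib_k)-\frac12\pa_i|b|^2$. Hence
\[
\pa_t\Delta\Phi=\pa_{ijk}(A_{ij}b_k)-\pa_{ij}(b\cdot\na A_{ij})-2\pa_{ij}(b_ib_j)+\Delta|b|^2 .
\]
By the symmetry of $\na b$ and $\na A$,
\[
\pa_j(A_{ij}b_k)=b_ib_k+\pa_k(A_{ij}b_j)-b\cdot\na A_{ik}.
\]
So the two sides of the claimed identity have the same Laplacian. Since $\Gamma\in L^{3/2,\infty}\cap L^\infty$, the functions $\Phi$, $A\na\Phi$ and $G[f]$ are bounded in $L^4$ by \eqref{basic}. After integration in time, the difference of the two sides is a harmonic element of $W^{-1,4}$, and so it vanishes.
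\end{proof}

\section{Proof of Theorem \ref{smooth}: Smoothing estimates}\label{sec3}

\begin{proof}[Proof of Theorem \ref{smooth}(1) and (2)]
Put $\rho_0=1/(100M)$ and $K=400M^2$. We study the inequality
\begin{equation}\label{mor}
f(t,B_r(x))\le Kr\lr x^{-3}.
\end{equation}
By the energy bound, it holds at all times if $\rho_0\le r/\lr x\le1/2$.

\step{Step 1: Rescaling.}
Fix $x_0\in\R^3$, $0<\rho\le\rho_0$ and $t_1\in[0,T)$. With $c=c(M)\le1$ chosen below, set
\begin{gather*}
R=\lr{x_0},\quad r=\rho R,\quad L=\frac1{8\rho},\quad \tau=r^2R^3,\quad S=\min\Big\{c,\frac{T-t_1}\tau\Big\},\\
\tilde f(s,y)=\tau f(t_1+\tau s,x_0+ry).
\end{gather*}
This is a solution of total mass $8R^2L$. Diffusion matrices are multiplied by $R^3$, and masses by $R^3/r$. For $|y|\le2L$ we have $\frac34R\le\lr{x_0+ry}\le\frac54R$. Suppose that
\begin{equation}\label{star}
\tilde f(s,B_\varrho(y))\le3K\varrho\qquad\text{for }0<s\le S,\quad|y|\le2L,\quad5\le\varrho\le2L .
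\end{equation}
Summing over dyadic shells, we find for $|y|\le L$
\[
\int\lr{y_*-y}^{-2}\tilde f(s,y_*)dy_*\ls K+R^2/L,\qquad \tr\bar A[\tilde f]\ls K\log L+R^2,
\]
with absolute constants. By \eqref{class}, the last integral in \eqref{lochyp} is at least $\Id/(2M)$. Also $S\le64TL^2R^{-5}$. So there is an absolute constant $C_1\ge1$ such that Proposition \ref{local} applies to $\tilde f$, with $C_1K$ in place of $K$ and $\eps=C_1(Kc+T)$, provided that $\eps\le1$.

Define $T_0=1/(128C_1^2)$. Choose $c\le T_0/K$ so small that the term $C\sqrt c$ in \eqref{loc2} is at most $K/4$. Then $\eps\le1$ and $32\eps C_1K\le K/2$. For $0<s\le S$ and $t=t_1+\tau s$, \eqref{star} thus implies
\begin{gather}
\Gamma(t,x_0)+\int_{B_{r/2}(x_0)}\frac{|\na f(t)|^2}{f(t)}dv\le\frac{Cr}{t-t_1},\label{res1}\\
\tilde f(s,B_1)\le\sup_{|y|\le L}\tilde f(0,B_2(y))+\tfrac34K.\label{res2}
\end{gather}
Finally, the balls in \eqref{star} correspond to balls $B_{r'}(x)$ with
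\begin{equation}\label{balls}
4\rho\le r'/\lr x\le1/2,\qquad r'^2\lr x^3\ge\tau,
\end{equation}
and \eqref{mor} for these balls implies \eqref{star}.

\step{Step 2: Proof of (1).}
For $\rho=\rho_0$, \eqref{star} always holds. Apply \eqref{res1} with $t_1=\max\{0,t-c\tau\}$. Since $t-t_1\ge c\rho_0^2t$, the right side is at most $C\lr{x_0}/t$. Summing over a lattice of centers gives (1).

\step{Step 3: Proof of (2).}
We claim that \eqref{mor} holds whenever
\begin{equation}\label{range}
0<r\le\lr x/2,\qquad r^2\lr x^3\ge\max\{\sigma^2,t/c\}.
\end{equation}
This is known for $r/\lr x\ge\rho_0$. Let $\rho<\rho_0$ and assume it for $r/\lr x\ge4\rho$. Take $x_0$ with $\tau\ge\sigma^2$, and $t_1=0$. By \eqref{balls}, the assumption gives \eqref{star}. The bound $\|f_0\|_{\fM,\sigma}\le M$ gives $\tilde f(0,B_5(y))\le100M\le K/4$ for $|y|\le L$. So \eqref{res2} reads $\tilde f(s,B_1)\le K$, which is \eqref{mor} for $B_r(x_0)$ and $t\le\min\{T,c\tau\}$. The claim follows by induction over the ranges $r/\lr x\ge4^{-j}\rho_0$.

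Now let $t\ge\sigma^2$ and $r_t=\sqrt{t/c}\,\lr x^{-3/2}$. If $r_t\le\rho_0\lr x$, the claim gives \eqref{star} for $x_0=x$, $r=r_t$, $t_1=0$, and \eqref{res1} yields
\[
\Gamma(t,x)\le Cr_t/t\le Ct^{-1/2}\lr x^{-3/2}.
\]
If $r_t>\rho_0\lr x$, the same bound follows from (1).

It remains to bound $\|f(t)\|_\fM$. For $r_t\le r\le\lr x/2$ we use the claim. For $r<r_t$ we have $f(t,B_r(x))\le r^2\Gamma(t,x)\le Cr\lr x^{-3}$. For $r>\lr x/2$ we have $\lr v\le3r$ on $B_r(x)$, and the energy bound suffices.
\end{proof}

The next proposition contains Theorem \ref{smooth}(3). It also shows that $tf$ is small where the potential of the datum is large. For a finite measure $\mu\ge0$, let
\[
P_\mu(x,r):=\int\big(r^2+|v-x|^2\big)^{-1/2}d\mu(v).
\]
By the triangle inequality,
\begin{equation}\label{Pcomp}
P_\mu(x,r)\le\sqrt2\,\frac{r'+|x-x'|}r\,P_\mu(x',r')\qquad(0<r\le r').
\end{equation}
In the rest of this section, implicit constants depend on $M$.

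\begin{prop}\label{point}
Let $f\in\cS(M,T)$, $\|f_0\|_\fM\le M$, $0<t\le T\le T_0$ and $x\in\R^3$. Put
\[
R=\lr x,\quad \ell=\sqrt t\,R^{-3/2},\quad \psi(v)=(\ell^2+|v-x|^2)^{-1/2},\quad \lambda=R^3P_{f_0}(x,\ell).
\]
Then $\lambda\gs R^2$, and
\begin{gather}
\Phi(t,x)\ls1+P_{f_0}(x,\sqrt t),\label{Phi}\\
tf(t,x)\ls\min\Big\{\lambda^{-1/8},\ e^{C\lambda}\,\ell\int\psi^2df_0\Big\}.\label{ptw}
\end{gather}
\end{prop}

\begin{proof}
\underline{Step 1: Comparison with the datum.}
For $0\le s\le t$ let $P(s)=\int\psi f(s)$ and $U(s)=\int\psi^2f(s)$. Jensen's inequality gives $P(s)\gs R^{-1}$. With $L=R/\ell$, the Morrey bound gives
\[
R^2\ls\lambda\ls R^2+\log L\ls R^2/t,\qquad U(s)\ls R^{-3}\ell^{-1}+R^{-2}\ls R^{-3/2}t^{-1/2}.
\]
By Theorem \ref{smooth}(2),
\[
2P(s)\le\Phi(s,x)\ls P(s)+\ell\,\Gamma(s,x)\ls\sqrt{t/s}\,P(s),
\]
and $\Phi(s,v)\le\Phi(s,x)+Cs^{-1/2}|v-x|$. As $\Phi$ and $\Gamma$ are bounded for positive times, \eqref{weak} applies to $\psi$ and $\psi^2$. Using $\psi\le\ell^{-1}$, we get
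\begin{align*}
|P'(s)|&\ls\big(\Phi(s,x)\ell^{-1}+s^{-1/2}\big)U(s)\ls(st)^{-1/2}P(s),\\
|U'(s)|&\ls\big(\Phi(s,x)\ell^{-2}+s^{-1/2}\ell^{-1}\big)U(s).
\end{align*}
The first line gives $P(s)\sim P(0)$. The second then gives $|U'|\ls\lambda(st)^{-1/2}U$. Hence
\begin{equation}\label{PU}
R^3\Phi(s,x)\sim\lambda,\qquad U(s)\le e^{C\lambda}U(0)\qquad(t/2\le s\le t).
\end{equation}
Since $P(0)\le\sqrt2P_{f_0}(x,\sqrt t)+\ell^{-1}f_0(B_{\sqrt t}(x))$, and the last term is bounded, \eqref{Phi} follows.

\step{Step 2: An anisotropic Sobolev inequality.}
Let $\tilde f(s,y)=tf(ts,x+\ell y)$ for $\frac12\le s\le1$. Its total mass is $R^2L$. For $|y|\le L/4$ and $\varrho\le L/4$,
\begin{equation}\label{tilde}
\tilde A\gs\Id,\qquad\tilde\Gamma\ls1,\qquad\tilde f(s,B_\varrho(y))\ls\varrho .
\end{equation}
Since $\sqrt\lambda\ls L$, we can fix $D\sim\sqrt\lambda$ with $D\le L/4$. Let $k(z)=\min\{|z|^{-1},D|z|^{-2}\}$. For $|y|\le D$ we have $|a(y-y_*)-a(y_*)|\ls k(y-y_*)+k(y_*)$. Therefore
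\[
|\tilde A(s,y)-\tilde A(s,0)|\ls\log(2+D)+DR^2/L\ls\lambda^{1/4},
\]
where we used $R^2/L=\sqrt{t/R}$ and $\lambda\ls R^2/t$. It follows that $\tilde A(s,0)\ls\lambda^{1/4}\tilde A(s,y)$ and $\tilde A(s,y)\ls D^2\Id$ on $B_D$.

By \eqref{basic}, no eigenvalue of $\tilde A(s,0)$ exceeds half of the trace. So two of them are at least a quarter of the trace, and $\det\tilde A(s,0)\gs\lambda^2$ by \eqref{PU} and \eqref{tilde}. The Sobolev inequality and a linear change of variables give, for $\varphi\in C_c^\infty(B_D)$,
\[
\|\varphi\|_{L^6}^2\ls\lambda^{-2/3}\int\tilde A(s,0)\na\varphi\cdot\na\varphi\,dy\ls\lambda^{-5/12}\int\tilde A(s,y)\na\varphi\cdot\na\varphi\,dy .
\]
Lemma \ref{moser} now yields $tf(t,x)\ls\lambda^{-5/8}\sup_s\tilde f(s,B_D)$. The two bounds in \eqref{ptw} follow from $\tilde f(s,B_D)\ls D$ and from $\tilde f(s,B_D)\le(1+D^2)R^3\ell\,U(ts)$.
\end{proof}

\begin{cor}\label{bad}
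Under the same assumptions, for every $\eps>0$ there are $\Lambda_0\ge1$ and $t_\eps>0$, depending only on $M$ and $\eps$, with the following property. If $t\le t_\eps$ and $\sqrt t\,\lr x^{3/2}\Gamma(t,x)\ge\eps$, then
\[
P_{f_0}(x,\sqrt t)\le\Lambda_0,\qquad f_0\big(B_{\Lambda_0\sqrt t}(x)\big)\ge\sqrt t/\Lambda_0 .
\]
\end{cor}

\begin{proof}
By \eqref{tilde}, for $\varrho\le L/4$,
\[
\eps\le\tilde\Gamma(1,0)\le4\pi\varrho\sup_{B_\varrho}\tilde f(1,\cdot)+C/\varrho+C\sqrt t .
\]
Take $\varrho=4C/\eps$ and $t_\eps$ small, and recall that $L\ge t^{-1/2}$. From here on, constants also depend on $\eps$. We find $x'$ with $|x'-x|\ls\sqrt t$ and $tf(t,x')\gs1$.

Apply Proposition \ref{point} at $x'$, with primes on the corresponding quantities. The first bound in \eqref{ptw} gives $\lambda'\ls1$. Hence $\lr{x'}\ls1$, $\ell'\sim\sqrt t$, and $P_{f_0}(x,\sqrt t)\ls1$ by \eqref{Pcomp}. The second bound gives, for any $n\ge1$,
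\[
1\ls\ell'\int\psi'^2df_0\le f_0(B_{n\ell'}(x'))/\ell'+2M/n .
\]
Choosing $n$ large finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{stab}: Stability}\label{sec4}

\subsection{Construction of the weight}
Let $\nu\ge0$ be a measure of mass $2$, let $\Lambda\ge1$, and put $r_k=2^{-k}$ for $k\ge0$. In view of Corollary \ref{bad}, define
\[
E_k:=\big\{x:\ P_\nu(x,r_k)\le\Lambda,\ \ \nu(B_{\Lambda r_k}(x))\ge r_k/\Lambda\big\}.
\]
Let $\cN_k$ be a maximal $2\Lambda r_k$-separated subset of $E_k$. The balls $B_{\Lambda r_k}(x)$, $x\in\cN_k$, are disjoint, so $\cN_k$ is finite. Set $\pi_{k,x}(v)=(1+|v-x|/r_k)^{-1}$. For $x\in\cN_j$,
\[
\pi_{j,x}(v)^2\le\Lambda(1+\Lambda)^2\int_{B_{\Lambda r_j}(x)}\frac{r_j\,d\nu(v_*)}{(r_j+|v-v_*|)^2}.
\]
Since $\sum_{j\le k}r_j(r_j+d)^{-2}\ls(r_k+d)^{-1}$ for $d\ge0$, there is $C_\Lambda\ge1$ such that
\begin{equation}\label{sparse}
\sum_{j\le k}\sum_{x\in\cN_j}\pi_{j,x}(v)^2\le C_\Lambda\,\frac{P_\nu(v,r_k)}\Lambda .
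\end{equation}
The right side is at most $C_\Lambda$ when $v\in E_k$.

A \emph{chain} of length $n$ consists of levels $k_1<\dots<k_n$ and points $x_i\in\cN_{k_i}$. Its \emph{jumps} are $d_i=\log_2(1+|x_{i+1}-x_i|/r_{k_i})$, $1\le i<n$. The next lemma says that long chains have large average jumps.

\begin{lem}\label{chain}
For every $\kappa\ge1$ there is $n_0=n_0(\Lambda,\kappa)$ such that every chain with $\sum_id_i\le\kappa n$ has length $n\le n_0$.
\end{lem}

\begin{proof}
Put $\mathsf n(u)=C_\Lambda(1+2^{u+2})^2$. By \eqref{sparse} at $v=x_m$, for every $m$,
\begin{equation}\label{count}
\#\{i\le m:\ |x_i-x_m|\le2^{u+2}r_{k_i}\}\le\mathsf n(u).
\end{equation}
Define $u_0=1$ and $u_{q+1}=8\kappa\,\mathsf n(u_q)$. The intervals $(u_q,u_{q+1}]$, $0\le q<\lceil8\kappa\rceil$, are disjoint. So one of them, say $(u,u']$, satisfies
\[
\sum_{j:\ u<d_j\le u'}d_j\le n/8 .
\]
Cut the chain between $j$ and $j+1$ whenever $d_j>u'$. This produces at most $1+\kappa n/u'$ blocks. Call $i$ \emph{shadowed} if there is $j\ge i$ with $u<d_j\le u'$ and $j-i\le2d_j$. Each such $j$ shadows at most $3d_j$ indices, so at most $3n/8$ indices are shadowed.

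Let $i$ be unshadowed, and let $m$ be the last index of its block. For $i\le j<m$, either $d_j\le u$ or $d_j<(j-i)/2$. Since $r_{k_j}\le2^{-(j-i)}r_{k_i}$,
\[
|x_i-x_m|\le\sum_{j=i}^{m-1}2^{d_j}r_{k_j}\le2^ur_{k_i}\sum_{l\ge0}2^{-l/2}\le2^{u+2}r_{k_i}.
\]
By \eqref{count}, each block contains at most $\mathsf n(u)$ unshadowed indices. Thus
\[
n\le\tfrac38n+\mathsf n(u)(1+\kappa n/u')=\tfrac12n+\mathsf n(u),
\]
and we may take $n_0=2\,\mathsf n(u_{\lceil8\kappa\rceil})$.
\end{proof}

\begin{prop}\label{weight}
Given $N\ge1$, define $\Psi_{-1}=1$ and
\[
\Psi_k(v)=\Psi_{k-1}(v)+N\sum_{x\in\cN_k}\Psi_{k-1}(x)\,\pi_{k,x}(v)^{5/2}.
\]
Then, for every $k\ge0$:
\begin{itemize}
\item[(i).] $\Psi_k$ is an $\cA_1$ weight with an absolute constant.
\item[(ii).] $\Psi_k\ge N(1+2\Lambda)^{-5}\Psi_{k-1}$ on $E_k$.
\item[(iii).] $(1+P_\nu(v,r))|\na\log\Psi_k(v)|^2\le20\Lambda r^{-2}$ for $r\le r_k$ and almost every $v$.
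\item[(iv).] $1\le\Psi_k\le C(\Lambda,N)/r_k$.
\end{itemize}
\end{prop}

\begin{proof}
The function $\Psi_k$ is a positive combination of $1$ and of translates and dilates of $(1+|v|)^{-5/2}$. This gives (i), by Lemma \ref{muck}.

If $v\in E_k$, there is $x\in\cN_k$ with $|v-x|\le2\Lambda r_k$. Then $\pi_{k,x}(v)\ge(1+2\Lambda)^{-1}$ and $\Psi_{k-1}(x)\ge(1+2\Lambda)^{-5/2}\Psi_{k-1}(v)$. This gives (ii).

Next, unless $\Psi_k\equiv1$, we have $|\na\log\Psi_k(v)|\le5/(2d)$, where $d$ is the minimum of $r_j+|v-x|$ over $j\le k$ and $x\in\cN_j$. Here $d\ge r$, and $P_\nu(v,r)\le\sqrt2\Lambda d/r$ by \eqref{Pcomp}. This gives (iii).

Finally, let $x\in\cN_k$. Expanding the recursion,
\[
\Psi_{k-1}(x)=\sum_{n\ge1}N^{n-1}\sum\ \prod_{i=1}^{n-1}\Big(2^{-d_i/2}\,\pi_{k_i,x_i}(x_{i+1})^2\Big),
\]
where the inner sum is over the chains of length $n$ with $(k_n,x_n)=(k,x)$. Without the factors $2^{-d_i/2}$, the inner sum is at most $C_\Lambda^{n-1}$: sum over $(k_1,x_1)$, then over $(k_2,x_2)$, and so on, using \eqref{sparse} each time. Choose $\kappa$ with $2^{\kappa/2}=2NC_\Lambda$. By Lemma \ref{chain},
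\[
\Psi_{k-1}(x)\le\sum_{n\le n_0}(NC_\Lambda)^{n-1}+\sum_{n>n_0}2^{-n}\le C(\Lambda,N).
\]
Inserting this in the recursion and using \eqref{sparse} once more, we get $\Psi_k\le1+C(\Lambda,N)P_\nu(\cdot,r_k)$. Since $P_\nu(\cdot,r_k)\le2/r_k$, (iv) follows.
\end{proof}

\subsection{The energy estimate}
We first record a modulus of continuity at $t=0$. If $\beta(s):=\int_0^s(1+\|\Gamma(t)\|_{L^\infty})dt$ is finite, then
\begin{equation}\label{modulus}
W_1(f(s),f_0)\ls\beta(s)+\beta(s)^{1/2}.
\end{equation}
Indeed, mollify a $1$-Lipschitz function at scale $\varrho$, which changes it by at most $\varrho$. By \eqref{weak} and \eqref{basic}, the integral of the mollified function changes by $O((1+\varrho^{-1})\beta(s))$ between times $0$ and $s$. Take $\varrho=\beta(s)^{1/2}$.

\begin{proof}[Proof of Theorem \ref{stab}]
Let $\delta=W_1(f_0,g_0)\ls1$ and $h=\Phi[f]-\Phi[g]$. Then $\|h\|_{L^2}=8\pi\|f-g\|_{\dot H^{-2}}$ and $A[f]-A[g]=\cR h$.

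\step{Step 1: Short times.}
By scaling and $\lr v^{1/2}\le\lr x^{1/2}+|v-x|^{1/2}$,
\[
\int\lr v^{1/2}\Big|\frac1{|v-x|}-\frac1{|v-y|}\Big|^2dv\ls|x-y|\,(\lr x+\lr y)^{1/2}.
\]
Integrate against an optimal coupling of $f(s)$ and $g(s)$, using the inequalities of Minkowski and Cauchy--Schwarz. With \eqref{modulus} and Theorem \ref{smooth}(2), this gives
\begin{equation}\label{short}
\int\lr v^{1/2}h(s)^2dv\ls W_1(f(s),g(s))\ls\delta+s^{1/4}.
\end{equation}
This proves the theorem for $t\le\delta$. From now on we fix $s>0$ with $\delta\le s<T$ and work on $[s,T]$.

\step{Step 2: The weighted inequality.}
Apply Proposition \ref{weight} with $\nu=f_0+g_0$. The parameters $\Lambda$, $N$ and $\alpha\in(0,1/20]$ will be chosen in Step 3. For $t=4^{-k-\vartheta}$ with $0\le\vartheta\le1$, put
\[
\Psi(t)=\Psi_k^\vartheta\,\Psi_{k-1}^{1-\vartheta},\qquad w=\lr v^{1/2}\Psi^\alpha .
\]
Write $\Gamma=\Gamma[f+g]$ and $\gamma=\sqrt t\,\lr v^{3/2}\Gamma$. By Theorem \ref{smooth}(2), $\gamma\le C_2=C_2(M)$, and so $\lr v^3\Gamma^2\le C_2\gamma/t$. By Lemma \ref{muck}, the three weights
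\[
w\lr v^{-3}=\Psi^\alpha\lr v^{-5/2},\qquad \gamma w=\sqrt t\,\frac{\Psi^\alpha\Gamma}{\lr v^{-2}},\qquad \frac\gamma w=\sqrt t\,\frac\Gamma{\Psi^\alpha\lr v^{-1}}
\]
are in $\cA_2$ with absolute constants. Thus $\cR$ is bounded on the corresponding $L^2$ spaces, uniformly in all the parameters.

By Proposition \ref{poteq},
\[
\pa_th=\na\cdot\big(A[f]\na h+(\cR h)\,b[g]\big)+\cR:(G[f]-G[g]),\qquad|G[f]-G[g]|\ls\Gamma\,|\cR\na h| .
\]
On $[s,T]$ we have $\Gamma\le C_s\lr v^{-3/2}$, so $\int\lr v^{1/2}(\Gamma^2+\Gamma^4)\le C_s\int\Gamma^{5/3}$ is bounded. Together with \eqref{short}, this shows that $\lr v^{1/4}h\in L^\infty_tH^1$ and $\lr v^{1/4}\pa_th\in L^\infty_tH^{-1}$. Also $\log\Psi$ is bounded and Lipschitz on $[s,T]\times\R^3$. So we may test the equation with $wh$. Set
\begin{gather*}
X=\int wh^2,\qquad Y=\int wA[f]\na h\cdot\na h,\\
Z=\frac1t\int\gamma wh^2,\qquad Z'=\int\Phi[f]\,|\na\log w|^2wh^2 .
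\end{gather*}
Since $M^{-1}\lr v^{-3}\Id\le A[f]\le\Phi[f]\,\Id$, we have
\begin{align*}
\Big|\int h\,A[f]\na h\cdot\na w\Big|&\le(YZ')^{1/2},\\
\Big|\int(\cR h)b[g]\cdot\na(wh)\Big|&\ls\Big(\frac1t\int\gamma w|\cR h|^2\Big)^{1/2}(Y+Z')^{1/2}\ls Z^{1/2}(Y+Z')^{1/2},\\
\int|\cR(wh)|\,\Gamma\,|\cR\na h|&\ls\Big(\frac1t\int\frac\gamma w|\cR(wh)|^2\Big)^{1/2}\Big(\int w\lr v^{-3}|\cR\na h|^2\Big)^{1/2}\ls(ZY)^{1/2}.
\end{align*}
The dissipation $-2Y$ absorbs the factors $Y$. With $C_3$ depending only on $M$, we get
\begin{equation}\label{energy}
\frac{dX}{dt}\le\int\Big(\alpha\,\pa_t\log\Psi+C_3\frac\gamma t+C_3\Phi[f]\,|\na\log w|^2\Big)wh^2\,dv .
\end{equation}

\step{Step 3: Choice of the parameters.}
Let $\eps=1/(40C_3)$, take $\Lambda_0$ and $t_\eps$ from Corollary \ref{bad}, and put $\Lambda=2\Lambda_0+1$. Suppose that $s\le t\le t_\eps$, $r_k/2\le\sqrt t\le r_k$ and $\gamma(t,v)\ge2\eps$. Then the corollary applies at $(t,v)$ to $f$ or to $g$. Moreover $|P_{f_0}(v,r_k)-P_{g_0}(v,r_k)|\le\delta r_k^{-2}\le1$. Hence $v\in E_k$.

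Next, \eqref{Phi} and Proposition \ref{weight}(iii) with $r=\sqrt t$ give
\[
\Phi[f]\,|\na\log w|^2\le C(M)\big(t^{-1/2}+\Lambda\alpha^2/t\big).
\]
This bound does not involve $N$. Fix $\alpha$ so that $C_3C(M)\Lambda\alpha^2\le1/20$.

Finally, $t\,\pa_t\log\Psi=-\log_4(\Psi_k/\Psi_{k-1})\le0$. By Proposition \ref{weight}(ii), we can fix $N$ so large that $\alpha t\,\pa_t\log\Psi\le-C_2C_3$ on $E_k$. For $t\le t_\eps$, the first two terms in \eqref{energy} then add up to at most $2\eps C_3/t=1/(20t)$ at every point. For $t>t_\eps$ they are bounded above by $C_2C_3/t_\eps$. All the parameters depend only on $M$, and
\[
\frac{dX}{dt}\le\Big(\frac1{10t}+\frac C{\sqrt t}\Big)X\qquad\text{on }[s,T].
\]
Proposition \ref{weight}(iv) gives $\Psi(s)^\alpha\ls s^{-1/40}$. By Gronwall's lemma and \eqref{short},
\[
\|h(t)\|_{L^2}^2\le X(t)\ls s^{-1/10}\,s^{-1/40}\,s^{1/4}=s^{1/8}\qquad(s\le t\le T).
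\]
Take $s=\delta$ if $\delta>0$, and let $s\to0$ if $\delta=0$.
\end{proof}

\section{Proof of Theorem \ref{main}: Global existence and uniqueness}\label{sec5}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Let $f_0^n\in C_c^\infty$ be probability densities with bounded energies that converge narrowly to $f_0$. Let $f^n$ be the global solutions given by Lemma \ref{GSlem}(ii).

\step{Step 1: Uniform coercivity.}
Take $\varphi_i$ as in \eqref{three}, and $m>0$ with $\int\varphi_if_0^n\ge2m$ for large $n$. Let $T_n\le T_0$ be the largest time up to which $f^n(t)$ satisfies \eqref{three}. Then $f^n\in\cS(M,T_n)$, with $M$ independent of $n$. By Theorem \ref{smooth}(1) and \eqref{basic}, $\Phi[f^n]\le C\lr v^{1/2}t^{-1/2}$. The symmetrized form of \eqref{weak} gives, for $\varphi\in C_c^2$,
\begin{equation}\label{trace}
\Big|\int\varphi\,(f^n(t)-f_0^n)\,dv\Big|\le C\|\na^2\varphi\|_{L^\infty}\sqrt t\qquad(t\le T_n).
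\end{equation}
Taking $\varphi=\varphi_i$ shows that $T_n\ge T_1$ for some $T_1>0$ independent of $n$.

By Theorem \ref{smooth}(1) and the Sobolev inequality, $\int\lr v^{-18}f^n(T_1)^3\le C$. Since $f\log f\le\lr v^{-18}f^3+9f\log\lr v$, the entropies are uniformly bounded above at time $T_1$, and hence afterwards. By Proposition \ref{coer}, $f^n\in\cS(M',T)$ for all $T$, with $M'$ independent of $n$ and $T$.

\step{Step 2: Passage to the limit.}
Theorem \ref{smooth}(1), applied to time translates, gives $\Gamma[f^n]\le C\lr v(1+1/t)$. So on compact subsets of $(0,\infty)\times\R^3$ the equations are uniformly parabolic, with $A$, $\na A$ and $b$ uniformly bounded. The De Giorgi--Nash--Moser theory gives uniform local H\"older bounds for $f^n$.

Split the convolution $a*f^n$ with a smooth cutoff. The distant part is smooth in $v$ and, by \eqref{weak}, Lipschitz in $t$. The nearby part is at least as regular as $f^n$ is locally. Interior Schauder estimates then bound all $\pa_v^\beta f^n$ and $\pa_t\pa_v^\beta f^n$ in local H\"older norms. A subsequence converges locally uniformly, with these derivatives, to a function $f$ solving the equation. The energy bound passes to the limit and shows that $f(t)$ has mass one. By \eqref{trace}, $f(t)\to f_0$ narrowly.
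\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Let $f,g$ be solutions on $[0,T]$ with datum $f_0$. By Corollary \ref{inclass}, both lie in $\cS(M,T)$ for some $M\ge\|f_0\|_\fM$. On $[0,\min\{T,T_0\}]$, Theorem \ref{stab} gives $f=g$ and Theorem \ref{smooth} gives the stated bounds. If $T>T_0$, then $\|f(T_0)\|_\fM<\infty$ and we start again from $T_0$. Since $T_0$ is absolute, finitely many steps cover $[0,T]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3)]
Let $\Theta(M)\ge M$ be a nondecreasing function that bounds the constants in Theorem \ref{smooth}(2) and Theorem \ref{stab}. Choose $\omega$ with the stated properties, growing so slowly that
\[
\Theta\big(\Theta(\omega(\sigma)^2)\big)\le\log(1/\sigma)\qquad\text{for all small }\sigma .
\]
Let $f,g$ be solutions on $[0,T]$ with datum $f_0$, and assume first that $T\le T_0$. Put $M_s=\omega(\sqrt s)^2$. For small $s$ we have $f,g\in\cS(M_s,T)$ and $\|f_0\|_{\fM,\sqrt s}\le M_s$. Theorem \ref{smooth}(2) with $\sigma=\sqrt s$ gives
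\[
\|f(s)\|_\fM+\sqrt s\,\|\Gamma[f(s)]\|_{L^\infty}\le\Theta(M_s)\le\log(1/s),
\]
and the same holds for $g$. By \eqref{modulus}, $W_1(f(s),g(s))\le s^{1/5}$ for small $s$. Now apply Theorem \ref{stab} from the initial time $s$, with $M=\Theta(M_s)$. For $s<t\le T$,
\[
\|f(t)-g(t)\|_{\dot H^{-2}}\le s^{1/80}\log(1/s).
\]
Letting $s\to0$ gives $f=g$. Since $\|f(s)\|_\fM<\infty$ for small $s>0$, part (2) extends the equality to any $T$.
\end{proof}

\section{Appendix}

\begin{lem}[Guillen--Silvestre {\cite[Lemma 9.1 and Theorem 1.2]{GS}}]\label{GSlem}
\leavevmode
\begin{itemize}
\item[(i).] Let $F>0$ be an even $C^2$ function on $\Sp$, and $V_k=(e_k\times z)\cdot\na_z$. Then
\[
\sum_{j,k}\int_{\Sp}F\,(V_jV_k\log F)^2\ge\frac{19}4\sum_k\int_{\Sp}F\,(V_k\log F)^2 .
\]
\item[(ii).] If $f_0\ge0$ is nonzero and bounded by a Maxwellian, then \eqref{landau} has a global classical solution. For $t>0$ it is smooth, positive and in the Schwartz class. In particular it conserves mass and energy, and its entropy does not increase.
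\end{itemize}
\end{lem}

The next lemma is Moser's local maximum principle. We need the dependence on the Sobolev constant.

\begin{lem}\label{moser}
Let $u>0$ be a classical solution of $\pa_su=\na\cdot(A\na u-bu)$ on $[\frac12,1]\times\overline{B_D}$, with $A$ symmetric. Suppose that $0<A\le C_*D^2\Id$, that $A^{-1}b\cdot b\le C_*$, and that at each time $\|\varphi\|_{L^6}^2\le\Sigma\int A\na\varphi\cdot\na\varphi$ for all $\varphi\in C_c^\infty(B_D)$. Then
\[
u(1,0)\le C(C_*)\,\Sigma^{3/2}\int_{1/2}^1\int_{B_D}u\,dy\,ds .
\]
\end{lem}

\begin{proof}
Let $O_\varrho=[1-\varrho/2,1]\times B_{\varrho D}$ and $d\mathfrak m=\Sigma^{3/2}dy\,ds$. For $\frac12\le\varrho'<\varrho\le1$ and $q\ge2$, test the equation with $\zeta^2u^{q-1}$, where $\zeta$ is a cutoff between $O_{\varrho'}$ and $O_\varrho$. This gives
\[
\sup_s\int\zeta^2u^q+\iint A\na(\zeta u^{q/2})\cdot\na(\zeta u^{q/2})\le\frac{Cq^2}{(\varrho-\varrho')^2}\iint_{O_\varrho}u^q .
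\]
By the Sobolev and H\"older inequalities,
\[
\int_{O_{\varrho'}}u^{5q/3}d\mathfrak m\le\Big(\frac{Cq^2}{(\varrho-\varrho')^2}\int_{O_\varrho}u^qd\mathfrak m\Big)^{5/3},
\]
with $C=C(C_*)$. Iteration yields $\sup_{O_{\varrho'}}u^2\le C(\varrho-\varrho')^{-5}\int_{O_\varrho}u^2d\mathfrak m$. Hence $\sup_{O_{\varrho'}}u\le\frac12\sup_{O_\varrho}u+C(\varrho-\varrho')^{-5}\int_{O_1}u\,d\mathfrak m$. The usual iteration in $\varrho$ removes the first term.
\end{proof}

Write $\lr w_B$ for the average of $w$ on a ball $B$. A weight is in the Muckenhoupt class $\cA_1$ if $\lr w_B\le C\operatorname{ess\,inf}_Bw$ for all balls. It is in $\cA_2$ if $\lr w_B\lr{w^{-1}}_B\le C$ for all balls.

\begin{lem}\label{muck}
\leavevmode
\begin{itemize}
\item[(i).] The weights $|v|^{-\beta}$, $(1+|v|)^{-\beta}$ and $\lr v^{-\beta}$ are in $\cA_1$ for $0\le\beta<3$. For $1\le q<3/2$ and $0\le f\in L^1$, $f\ne0$, the weight $\Gamma[f]^q$ is in $\cA_1$ with a constant depending only on $q$.
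\item[(ii).] Translations, dilations, positive combinations and geometric means $w_1^\vartheta w_2^{1-\vartheta}$ preserve $\cA_1$, without increasing the largest constant.
\item[(iii).] If $w_1,w_2\in\cA_1$, then $w_1/w_2\in\cA_2$, with the product of the two constants.
\item[(iv).] If $w\in\cA_2$, then $\cR$ is bounded on $L^2(w\,dv)$, with a norm controlled by the $\cA_2$ constant.
\end{itemize}
\end{lem}

\begin{proof}
The first assertion in (i) is classical. The second follows from it by Minkowski's inequality:
\[
\lr{\Gamma^q}_B^{1/q}\le\int f_*\,\big\langle|\cdot-v_*|^{-2q}\big\rangle_B^{1/q}dv_*\le C_q\inf_B\Gamma .
\]
Parts (ii) and (iii) follow from the definitions and H\"older's inequality. Part (iv) is the theorem of Coifman and Fefferman \cite{CF}.
\end{proof}

\end{document}
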